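\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\U{{\mathbb U}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\MM{{\mathcal M}}
\def\OO{{\mathcal O}}
\def\Hom{\mathrm{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\title{Maximal variation of singular curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
In this note we determine when the curves of a given geometric genus $g\ge 3$ on a fixed complex projective K3 surface $S$ vary as much as possible in moduli. The curves may have arbitrary degree and arbitrary singularities.

Let $L$ be a line bundle on $S$, and let $V$ be an irreducible component of the Severi variety $V_{L,g}$ of integral curves of geometric genus $g$ in $|L|$. Then $\dim V=g$, and normalization defines the moduli map
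$$V\dashrightarrow \MM_g .$$
Chen and Gounelas \cite[\S 2]{CG1} record the expectation that this map is generically finite for ``most'' $L$. We prove that for $g\ge 3$ it is generically finite for all $S$, $L$ and $V$, with one kind of exception: the curves come from an abelian surface dominating $S$, on which they can be translated. If $S$ has Picard number one, there is no exception in any genus $g\ge 1$.

A curve in a fiber of the moduli map gives a dominant rational map from a product of two curves to $S$. Whether such maps exist for a very general $S$ is a separate question, also raised in \cite{CG1}, and we do not decide it. We use the stronger information that such a curve passes through the general point of $V$.

The closest earlier result is due to Chen and Gounelas \cite{CG1}. On every $S$ and for every $g\ge 1$ they constructed infinitely many components $V$ with generically finite moduli map. Flamini, Knutsen, Pacienza and Sernesi \cite{FKPS}, Kemeny \cite{Kem}, and Ciliberto, Flamini, Galati and Knutsen \cite{CFGK} studied the moduli of nodal curves when the polarized surface is general and is allowed to move.

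Much more is known about smooth curves. Dutta and Huybrechts \cite{DH} proved maximal variation in non-primitive ample base point free linear systems. Bakker \cite{Bak}, following work of van Geemen and Voisin \cite{GV}, proved Matsushita's conjecture that a Lagrangian fibration of a compact hyperk\"ahler manifold is either isotrivial or of maximal variation. This applies to the jacobians of the smooth curves in an ample linear system on $S$. Further results on smooth members of linear systems are in \cite{BP}, \cite{CG2} and \cite{FG}.

Our proof needs no degeneration of the curves and no prior knowledge of the monodromy. The directions in which the curve keeps its moduli turn out to form a flat subbundle of the Hodge bundle. Contracting them with the symplectic form produces closed $1$-forms, and these descend to a surface which is \'etale over $S$. We borrow three ideas. One is the symmetry of the differential of the period map found by Donagi and Markman \cite{DM}. Another is to study the K\"unneth component of the $2$-form on an isotrivial family, as in \cite{GV} and \cite{BP}. The third is to control a fundamental group by curves passing through a fixed point, as in \cite{Nori} and \cite{Kol}.

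\section{Main result}
\label{mainr}
We work over $\C$. Let $S$ be a projective K3 surface, $\sigma$ a non-zero holomorphic $2$-form on $S$, $\rho(S)$ the Picard number, and $T(S)\subset H^2(S,\Q)$ the transcendental part. A {\sl Severi component of genus} $g$ is an irreducible component $V$ of some $V_{L,g}$, with its reduced structure. If $g\ge 1$, then $\dim V=g$ and the normalization map $C\to S$ of the general member of $V$ is an immersion (\cite{DS}; \cite[Prop.~2.5]{CG1}). We say that $V$ has {\sl maximal variation} if its image in the coarse moduli space of curves of genus $g$ has dimension $g$.

Let $A$ be an abelian surface and $\varphi:A\dashrightarrow S$ a dominant rational map. It is defined on the complement $A^0$ of a finite set. The form $\varphi^*\sigma$ extends to a non-zero holomorphic $2$-form on $A$, so it has no zeros and $\varphi:A^0\to S$ is \'etale. We say that $V$ is {\sl of Kummer type} if, for some such $A$ and $\varphi$, the normalization map of the general member of $V$ factors through $\varphi:A^0\to S$.

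\begin{thm}
\label{main}
Let $V$ be a Severi component of genus $g\ge 3$ on $S$. If $V$ is not of Kummer type, then it has maximal variation. If $V$ is of Kummer type, then its image in $\MM_g$ has dimension $g-2$.
\end{thm}

\begin{cor}
\label{dom}
All Severi components of genus at least $3$ on $S$ have maximal variation if and only if there is no dominant rational map from an abelian surface to $S$. This is the case whenever $\rho(S)\le 16$.
\end{cor}

\begin{cor}
\label{allg}
Suppose that $\rho(S)\le 16$, and that either $\rho(S)$ is odd or all endomorphisms of the Hodge structure $T(S)$ are scalars. Then every Severi component of genus $g\ge 1$ on $S$ has maximal variation.
\end{cor}

\begin{cor}
\label{jac}
Let $V$ be a Severi component of genus $g\ge 3$ which is not of Kummer type. Let $K$ be an algebraic closure of $\C(V)$ and $J/K$ the jacobian of the normalization of the generic member of $V$. Then $\Hom(J,B_K)=0$ for every complex abelian variety $B$.
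\end{cor}

\begin{exs}
\label{ex}
\begin{enumerate}
\item
Let $\varphi:A^0\to S$ be as above, and let $C\subset A^0$ be a smooth complete curve of genus $g\ge 2$ which $\varphi$ maps birationally onto its image. The curves on $A$ algebraically equivalent to $C$ form an irreducible family of dimension $g$, whose general member has the same properties. Since $\varphi$ has finite fibers, their images form a family of dimension $g$. This family is therefore dense in a Severi component, which is of Kummer type.

Such a curve $C$, with $g\ge 3$, exists for every $\varphi$. Indeed, fix $a\in A^0$ and take a general member through $a$ of a sufficiently ample linear system. It misses $A\setminus A^0$ and the other points of $\varphi^{-1}(\varphi(a))$. As $\varphi$ is \'etale at $a$, the map $C\to\varphi(C)$ has degree one.
\item
Let $S$ be the Kummer surface of $A$ and $C\subset A$ any smooth curve of genus $g\ge 2$. A general translate of $C$ misses $A[2]$ and is not stable under $-1$, so (1) applies to it. Thus components of Kummer type occur in every genus $g\ge 2$.
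\end{enumerate}
\end{exs}

\begin{rem}
In genus one there are further exceptions, given by isotrivial elliptic fibrations. In genus two, for surfaces not covered by Corollary \ref{allg}, we do not know whether every exception is of Kummer type. The assumption $g\ge 3$ is needed only in Step 1 of Section \ref{forms}.
\end{rem}

Let $V$ be a Severi component of genus $g\ge 2$, and let $r$ be the dimension of the general fiber of its moduli map. A {\sl family over} $V$ consists of a smooth irreducible variety $Z$ with an \'etale morphism to $V$, a smooth projective family of curves $\pi:\CC\to Z$, and a morphism $\nu:\CC\to S$. We require that, for each $z\in Z$, the restriction $\nu_z$ of $\nu$ to $C_z=\pi^{-1}(z)$ is an immersion and is the normalization of the corresponding member of $V$. To obtain such a family, normalize the universal curve and shrink $V$. By an {\sl \'etale base change} we mean replacing $Z$ by an irreducible variety \'etale over it, for instance a dense open subset.

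The main work goes into the next statement.

\begin{thm}
\label{main2}
Let $(\pi,\nu)$ be a family over $V$, and suppose that $g\ge 3$ and $r>0$. After an \'etale base change, $\nu$ factors as
$$\CC\xrightarrow{\ j\ }X\xrightarrow{\ \varphi\ }S,$$
where $X$ is a smooth irreducible quasi-projective surface, $\varphi$ is \'etale, and the maps $H^1(X,\C)\to H^1(C_z,\C)$ are non-zero.
\end{thm}

Section \ref{proofmain} shows that it implies Theorem \ref{main} and Corollary \ref{dom}. Its proof occupies Sections \ref{def} and \ref{forms}. Corollary \ref{jac} is proved in Section \ref{def}, and Corollary \ref{allg} in Section \ref{low}.

\section{Proof of main result}
\label{proofmain}
Choose a family over $V$. We will see in Lemma \ref{basic} that
$$r=h^0(C_z,\nu_z^*T_S)$$
for general $z$. If $V$ is of Kummer type, then $\nu_z^*T_S$ is a pullback of $T_A$. It is therefore trivial, and $r=2$.

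Conversely, suppose that $r>0$, and let $j:\CC\to X$ be as in Theorem \ref{main2}. The complete curves $j(C_z)$ are algebraically equivalent, since $j$ is birational on each $C_z$. A non-empty fiber of $j$ has dimension at least $g-1>0$ and meets each $C_z$ in a finite set. Hence infinitely many distinct curves $j(C_z)$ pass through one point, and so their self-intersection is positive. By the lemma below, $X$ is an open subset of an abelian surface. This means that $V$ is of Kummer type, and Theorem \ref{main} follows.

\begin{lem}
Let $X$ be a smooth irreducible quasi-projective surface with an \'etale morphism $\varphi:X\to S$. Suppose that $H^1(X,\C)\ne 0$ and that $X$ contains a complete irreducible curve $\Gamma$ with $\Gamma^2>0$. Then $X$ is isomorphic to an open subset of an abelian surface.
\end{lem}

\begin{proof}
Choose a smooth projective compactification $\bar X$ to which $\varphi$ extends, and such that $\bar X\setminus X$ is a union of irreducible curves $D_1,\dots,D_k$. We have $D_i\cdot\Gamma=0$ for all $i$.

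The classes of all the irreducible curves on $\bar X$ orthogonal to $\Gamma$ are linearly independent. Indeed, a relation among them gives numerically equivalent effective divisors $P$ and $N$ without common components and orthogonal to $\Gamma$. Then $P^2=P\cdot N\ge 0$. By the Hodge index theorem $P$ is numerically trivial, so $P=N=0$. The exact sequence
$$0\to H^1(\bar X,\C)\to H^1(X,\C)\to\bigoplus_{i=1}^k\C\cdot[D_i]\to H^2(\bar X,\C)$$
now shows that $b_1(\bar X)>0$.

The divisor $K_{\bar X}$ of $\varphi^*\sigma$ is effective and is supported on the $D_i$. Let $n\ge 1$ and $D\in|nK_{\bar X}|$. Since $\Gamma$ is nef and $D\cdot\Gamma=0$, all components of $D$ are orthogonal to $\Gamma$. By linear independence, $D=nK_{\bar X}$. Thus all plurigenera of $\bar X$ are equal to $1$.

A surface of Kodaira dimension zero with $p_g=1$ and $b_1>0$ has an abelian surface $A$ as its minimal model \cite[Ch.~VIII]{Bea}. The support of $K_{\bar X}$ is the exceptional locus of $\bar X\to A$, and it is disjoint from $X$. So $X\to A$ is an open immersion.
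\end{proof}

The first assertion of Corollary \ref{dom} follows from Theorem \ref{main} and Example \ref{ex}(1). For the second, note that a dominant rational map $A\dashrightarrow S$ embeds the irreducible Hodge structure $T(S)$ into the transcendental part of $H^2(A,\Q)$. The latter has dimension at most $5$, so $\rho(S)\ge 17$.

\section{Deformations of immersed curves}
\label{def}
Let $(\pi,\nu)$ be a family over a Severi component $V$ of genus $g\ge 2$. Put $\Omega=\nu^*\sigma$. Since $S$ is a surface,
\begin{equation}
\label{square}
d\Omega=0,\qquad \Omega\wedge\Omega=0 .
\end{equation}
Let $\EE=\pi_*\Omega^1_{\CC/Z}$ be the Hodge bundle, $\nabla$ the Gauss--Manin connection, and $\kappa:T_zZ\to H^1(C_z,T_{C_z})$ the Kodaira--Spencer map. For general $z$, the kernel of $\kappa$ has dimension $r$.

For $u\in T_zZ$, define a holomorphic $1$-form $\omega_u$ on $C_z$ by
$$\omega_u(t)=\Omega(\tilde u,t),\qquad t\in T_xC_z ,$$
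where $\tilde u\in T_x\CC$ is any lift of $u$. The choice of the lift does not matter, because $C_z$ is a curve.

\begin{lem}
\label{basic}
\begin{enumerate}
\item The map $u\mapsto\omega_u$ is an isomorphism $T_Z\to\EE$.
\item The morphism $\nu$ is smooth.
\item The kernel of $\kappa$ at $z$ is isomorphic to $H^0(C_z,\nu_z^*T_S)$.
\item For $u,v\in T_zZ$ we have $\kappa(u)\cup\omega_v=\kappa(v)\cup\omega_u$ in $H^1(C_z,\OO)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C=C_z$, and let $f\in H^0(S,L)$ be an equation of $\nu(C)$. A non-zero $u\in T_zZ$ is represented by a section $f'$ of $L$ which does not vanish identically on $\nu(C)$, and $df(d\nu(\tilde u))=-f'$ along $C$. So $d\nu(\tilde u)$ is transversal to $\nu(C)$ at a general point, and $\omega_u\ne 0$. Both bundles in (1) have rank $g$, which proves (1). The canonical system of $C$ has no base points, so (1) implies that $\Omega$ has no zeros. This is (2).

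The form $\sigma$ identifies the normal bundle of $\nu_z$ with $K_C$, and gives an exact sequence
$$0\to T_C\to\nu_z^*T_S\to K_C\to 0$$
with some extension class $e\in H^1(C,K_C^{-2})$. The section of the normal bundle defined by $u$ is $\omega_u$. Up to a universal sign, $\kappa(u)$ is its coboundary $e\cup\omega_u$ (see \cite[\S 3.4]{Ser}). This gives (4). Since $H^0(C,T_C)=0$, it also gives (3).
\end{proof}

\begin{lem}
\label{flatkernel}
Over a dense Zariski open subset of $Z$, every local holomorphic vector field $v$ with $\nabla\omega_v=0$ satisfies $\kappa(v)=0$.
\end{lem}

\begin{proof}
The differential of the period map sends $u$ to the map $\omega\mapsto\kappa(u)\cup\omega$, and $\kappa(u)\cup\omega$ is the image of $\nabla_u\omega$ in $H^1(C_z,\OO)$ \cite[\S 10.2]{Voi}. If $\nabla\omega_v=0$, Lemma \ref{basic} shows that $\kappa(v)\cup\omega=0$ for all $\omega\in H^0(C_z,K_{C_z})$. Thus $v$ is in the kernel of the differential of the period map.

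By the Torelli theorem, the maps from $Z$ to the moduli spaces of curves and of principally polarized abelian varieties have the same fibers. So over a dense open subset this kernel has dimension $r$, and it coincides with its subspace $\ker\kappa$.
\end{proof}

Together with Theorem \ref{main}, this gives Corollary \ref{jac}. Indeed, a non-zero homomorphism $J\to B_K$ is defined over $Z$ after an \'etale base change. The pullback of a suitable $1$-form on $B$ is then a non-zero flat section of $\EE$, and Lemma \ref{flatkernel} forces $r>0$.

We now prove that flat sections account for the whole kernel of $\kappa$. Here we use the compactness of $S$.

\begin{prop}
\label{flat}
After an \'etale base change, there exist a smooth morphism $\mu:Z\to M$ of relative dimension $r$, a smooth projective family of curves $\delta:\DD\to M$ with $\CC=\DD\times_MZ$, and a local subsystem $\U\subset R^1\pi_*\C$ such that
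$$\U_z=\{\omega_v\mid v\in\ker d\mu_z\}\qquad\text{for all } z\in Z .$$
\end{prop}

\begin{proof}
Restrict to the open subset of Lemma \ref{flatkernel} and add a level $3$ structure. We get a morphism from $Z$ to the fine moduli space of curves with such a structure. After shrinking $Z$, it is a smooth morphism $\mu$ onto a smooth locally closed subvariety $M$. Let $\delta$ be the universal curve over $M$. Then $\CC=\DD\times_MZ$ and $\ker d\mu=\ker\kappa$.

Embed $Z$ as a dense open subset in a smooth variety $\bar Z$ so that $\mu$ extends to a projective morphism $\bar\mu:\bar Z\to M$. After shrinking $M$, we may assume that $\bar\mu$ is smooth. The smooth variety $Y=\DD\times_M\bar Z$ contains $\CC$ as a dense open subset. Since $S$ is projective, $\nu$ extends to the complement of a subset of codimension at least $2$ in $Y$. Therefore $\Omega$ extends to a closed holomorphic $2$-form on all of $Y$.

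The morphism $Y\to M$ is smooth and projective, with fibers $D_m\times\bar Z_m$. The classes of the restrictions of $\Omega$ to these fibers form a flat section of the local system of second cohomology groups. Let $s$ be its K\"unneth component in $R^1\delta_*\C\otimes R^1\bar\mu_*\C$, viewed as a morphism of local systems
$$s:(R^1\bar\mu_*\C)^{\vee}\to R^1\delta_*\C .$$
Let $\U$ be the pullback to $Z$ of the image of $s$.

Fix $z\in Z$ and put $m=\mu(z)$. We may write
$$\Omega|_{D_m\times\bar Z_m}=\sum_i\eta_i\wedge\theta_i+\gamma,$$
where the $\eta_i$ form a basis of the holomorphic $1$-forms on $\bar Z_m$, the $\theta_i$ are holomorphic $1$-forms on $D_m$, and $\gamma$ is a holomorphic $2$-form on $\bar Z_m$. The classes of the $\eta_i$ are linearly independent, so $\U_z$ is the span of the $\theta_i$. In particular, local sections of $\U$ are flat sections of $\EE$. By Lemma \ref{flatkernel}, every element of $\U_z$ equals $\omega_v$ for some $v\in\ker d\mu_z$. Conversely, if $v\in\ker d\mu_z$, then $\omega_v=\sum_i\eta_i(v)\theta_i$ lies in $\U_z$.
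\end{proof}

\section{Closed $1$-forms}
\label{forms}
Let $g\ge 3$ and $r>0$, and let $\mu$ and $\U$ be as in Proposition \ref{flat}. A section of $\U$ over a small analytic open subset $U\subset Z$ has the form $\omega_v$ for a unique holomorphic vector field $v$ on $U$, and $v$ is tangent to the fibers of $\mu$. Hence $v$ lifts to the holomorphic vector field $\tilde v=(0,v)$ on $\pi^{-1}(U)=\DD\times_MU$. Let
$$\alpha_v=\iota_{\tilde v}\Omega$$
be the contraction of $\Omega$ with $\tilde v$. It is a holomorphic $1$-form on $\pi^{-1}(U)$. It restricts to $\omega_v$ on the fibers of $\pi$, and it vanishes on $\ker d\nu$.

\begin{proof}[Proof of Theorem \ref{main2}]
{\bf Step 1}. The form $\alpha_v$ is {\sl closed}.

Let $z\in U$ and $u\in T_zZ$, and let $\tilde u$ be a $C^\infty$ lift of $u$ of type $(1,0)$ along $C_z$. By Cartan's formula, the restriction of $\iota_{\tilde u}d\alpha_v$ to $C_z$ represents the class $\nabla_u\omega_v=0$ \cite[\S 9.2]{Voi}. This restriction does not depend on the lift. Computing it with local holomorphic lifts, we see that it is a holomorphic $1$-form. Being exact, it is zero. Thus $d\alpha_v$ is killed by contraction with the vectors tangent to the fibers of $\pi$. These fibers are compact and connected, so
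$$d\alpha_v=\pi^*\beta$$
for a holomorphic $2$-form $\beta$ on $U$.

Contracting $\Omega\wedge\Omega=0$ with $\tilde v$ gives $\alpha_v\wedge\Omega=0$. Differentiating and using \eqref{square}, we obtain
$$\pi^*\beta\wedge\Omega=0 .$$
For $t\in T_xC_z$, let $\lambda_t\in T_z^*Z$ be the linear form $u\mapsto\omega_u(t)$. Then $\iota_t\Omega=-\pi^*\lambda_t$, so contracting the last equation with $t$ gives $\beta_z\wedge\lambda_t=0$. As $x$ and $t$ vary, the $\lambda_t$ span $T^*_zZ$, by Lemma \ref{basic}(1). On a vector space of dimension $g\ge 3$, a $2$-form whose product with every linear form vanishes is zero. Hence $\beta=0$.

Since $\nu$ is a submersion and the closed form $\alpha_v$ vanishes on $\ker d\nu$, it is locally the pullback of a unique closed holomorphic $1$-form on an open subset of $S$.

\medskip
{\bf Step 2}. There is a factorization $\CC\xrightarrow{j}X\xrightarrow{\varphi}S$ of $\nu$ in which $\varphi$ is {\sl \'etale}, and $j$ is smooth and surjective with {\sl connected} general fiber.

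Let $S'$ be the normalization of $S$ in the algebraic closure of $\C(S)$ in $\C(\CC)$. Then $\nu$ is the composition of a morphism $j:\CC\to S'$ with irreducible general fiber and a finite morphism $\varphi:S'\to S$. Let $p\in\CC$. A local holomorphic section of $\nu$ through $p$ yields a local holomorphic section of $\varphi$ through $j(p)$. The normal surface $S'$ is locally irreducible, so the image of this section is a neighborhood of $j(p)$. Therefore $\varphi$ is \'etale at $j(p)$ and $j$ is smooth at $p$. We take $X=j(\CC)$, which is Zariski open in $S'$.

\medskip
{\bf Step 3}. There is a local system $\U_X$ of closed holomorphic $1$-forms on $X$ such that $j^*\U_X\cong\pi^*\U$, the isomorphism being given by pulling forms back to the curves $C_z$.

By Steps 1 and 2, each $p\in\CC$ has a connected open neighborhood $N$ on which the forms $\alpha_v$ are the pullbacks of the elements of a space $W$ of closed holomorphic $1$-forms on $j(N)$. We have $\dim W=r$, because $\omega_v$ is determined by its germ at $p$. Let $W_p$ be the space of germs of these forms at $j(p)$. It does not depend on $N$, and it is locally constant as $p$ moves in a fiber of $j$. So it depends only on $j(p)$ if the fiber through $p$ is connected.

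The same is then true for all fibers. Let $j(p)=j(p')$, and choose $(N,W)$ and $(N',W')$ for these two points. The connected component of $j(N)\cap j(N')$ containing $j(p)$ has a point over which the fiber of $j$ is connected. There the spaces of germs of $W$ and $W'$ agree. By the identity theorem, $W_p=W_{p'}$. Thus the spaces $W$ glue to the required local system.

\medskip
{\bf Step 4}. The local systems $\U_X$ and $\U$ have {\sl finite monodromy}.

Let $F$ be a connected fiber of $j$. It is smooth of dimension $g-1$. Consider the smooth connected variety $\CC_F=\CC\times_ZF$ and the morphism
$$q:\CC_F\to X,\qquad (x,p)\mapsto j(x).$$
By Step 3, $q^*\U_X$ is the pullback of $\U$ along $\CC_F\to F\to Z$. The pullback of $\U$ to $F$ is constant, again by Step 3, since $j(F)$ is a point. So $q^*\U_X$ is constant.

The morphism $q$ is dominant. Indeed, take $p\in F$ and a non-zero $w\in T_pF$, and put $z=\pi(p)$ and $u=d\pi(w)$. Since $\nu_z$ is an immersion, $u\ne 0$. Choose $x\in C_z$ and $t\in T_xC_z$ with $\omega_u(t)\ne 0$. The vectors $(t,0)$ and $(\tilde u,w)$ are tangent to $\CC_F$ at $(x,p)$, and their images in the tangent space of $X$ are independent, because $\Omega(\tilde u,t)\neq 0$.

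For a dominant morphism of smooth irreducible complex varieties, the image of the fundamental group has finite index (see \cite[Prop.~2.10]{Kol}). Hence $\U_X$ has finite monodromy. So does $\U$, because $\pi_1(\CC)\to\pi_1(Z)$ is surjective.

\medskip
{\bf Step 5}. Replace $X$ and $Z$ by the finite \'etale covers defined by the kernels of the two monodromy representations. Since $j^*\U_X\cong\pi^*\U$, the morphism $j$ lifts to a morphism from the new $\CC$ to the new $X$. Now $\U_X$ is constant of rank $r>0$. A non-zero global section of $\U_X$ is a closed $1$-form on $X$ whose pullback to each $C_z$ is a non-zero holomorphic $1$-form. Its class in $H^1(C_z,\C)$ is therefore non-zero.
\end{proof}

\section{Curves of genus one and two}
\label{low}
For $g\ge 3$, Corollary \ref{allg} is contained in Corollary \ref{dom}. Suppose that a Severi component of genus $g\in\{1,2\}$ does not have maximal variation. Over a curve in a general fiber of the moduli map, the family of normalizations is isotrivial, so it becomes trivial after a finite base change. We obtain a dominant rational map $C\times B\dashrightarrow S$, where $C$ and $B$ are smooth projective curves and $C$ has genus $g$. The following lemma rules this out. Its proof is a variant of the Kuga--Satake argument of van Geemen and Voisin \cite{GV}.

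\begin{lem}
Let $S$ be as in Corollary \ref{allg}, and let $C$ and $B$ be smooth projective curves. If $C$ has genus at most $2$, then there is no dominant rational map $C\times B\dashrightarrow S$.
\end{lem}

\begin{proof}
Put $T=T(S)$. We use the following results of Zarhin \cite{Zar}. The Hodge structure $T$ is irreducible, and its endomorphism algebra $E$ is a totally real field or a CM field. In the first case, the Hodge group of $T$ is the restriction of scalars to $\Q$ of the special orthogonal group of a non-degenerate quadratic form on the $E$-vector space $T$.

Put $d=[E:\Q]$ and $n=\dim_ET$, so that $dn=22-\rho(S)\ge 6$. By assumption, either $d=1$ or $dn$ is odd, and so $E$ is totally real. Let $T_0\subset T\otimes\C$ be the eigenspace of $E$ containing $\sigma$. It has dimension $n$ and also contains $\bar\sigma$. Thus either $d=1$ and $n\ge 6$, or $d$ and $n$ are both odd and at least $3$. In both cases the Lie algebra $\mathfrak s$ of the Hodge group of $T$ is simple over $\Q$, of absolute rank $d\lfloor n/2\rfloor\ge 3$, and $T_0$ is an irreducible $\mathfrak s_\C$-module.

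A dominant rational map $C\times B\dashrightarrow S$ gives an embedding of Hodge structures
$$T\hookrightarrow H^1(C,\Q)\otimes H^1(B,\Q).$$
Let $\mathfrak g$ be the Lie algebra of the Hodge group of $H^1(C,\Q)\oplus H^1(B,\Q)$. It is reductive and maps onto $\mathfrak s$. Hence $\mathfrak g=\mathfrak s\oplus\mathfrak g'$, where the ideal $\mathfrak g'$ acts trivially on $T$. The action of $\mathfrak g$ on $H^1(C,\Q)$ factors through a symplectic Lie algebra of rank at most $2$, so $\mathfrak s$ acts trivially there. It follows that $T_0$ occurs in the $\mathfrak s_\C$-module $H^1(B,\C)$. Its isotypic component has the form $T_0\otimes W$ for a non-zero $\mathfrak g'_\C$-module $W$.

Let $h\in\mathfrak g_\C$ be the element acting on classes of type $(a,b)$ as multiplication by $a-b$. Its component in $\mathfrak s_\C$ has the eigenvalues $2$, $0$ and $-2$ on $T_0$. Therefore $h$ has at least three distinct eigenvalues on $T_0\otimes W$. This is impossible, since its only eigenvalues on $H^1(B,\C)$ are $1$ and $-1$.
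\end{proof}

\end{document}
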